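# Dimension-free regularity of optimal transport on spheres, and the sharp Gaussian constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the quadratic optimal transport map between log-Lipschitz measures on a round sphere, or on any product of unit spheres, is bi-Lipschitz with an explicit dimension-free constant. This is the spherical form of a conjecture of Fathi, Mikulincer and Shenfeld. We also obtain dimension-free Lipschitz bounds for Dini-continuous log-densities, and a dimension-free Hölder exponent for bounded ones. In Gaussian space, where the conjecture was recently proved with a constant exp((4+o(1))L²), we show that the best constant is exactly 𝔼e^{L|Z|}, with Z standard normal.

## 1. Introduction

Throughout, "optimal map" refers to the cost $d^2/2$.

### Known results

Caffarelli [Caf] proved that the optimal map from the Gaussian measure $\gamma_d$ to a more log-concave measure is a contraction. Fathi, Mikulincer and Shenfeld [FMS] replaced convexity by the assumption that the perturbation is $L$-log-Lipschitz. They proved dimension-free Lipschitz bounds for the heat-flow map, which is in general not optimal. On the sphere with $\mathrm{Ric}=1$ their bound is $\exp(35(L+L^2))$. They conjectured dimension-free bounds for the optimal map [FMS, Conjecture 1], and suggested the Gaussian case as a starting point.

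**In Euclidean space**, Gozlan and Sylvestre [GS] obtained the large-scale bound $|Tx-Ty|\le|x-y|+8L$. Gwóźdź [G1] then proved the Gaussian conjecture, allowing perturbations of both marginals and more general Euclidean reference measures. For a Gaussian source her constant satisfies $\log C(L)=4L^2+\log L+O(1)$, against the lower bound $L^2/2$ from [FMS]. She also found sharp constants for a different class of targets, the compactly supported semi-log-concave ones [G2].

**On the sphere $S^n$**, optimal maps between smooth positive densities are smooth [DL, Loe]. For densities bounded above and below they are Hölder with exponent $1/(4n-1)$ [Loe], improved to $1/(2n-1)$ in [Liu]. Figalli, Kim and McCann [FKM] proved regularity on products of spheres. Ge and Serres [GeS] proved a perturbative contraction theorem for nearly round metrics. To my knowledge, no dimension-free modulus of continuity was known for the optimal map between log-Lipschitz densities on spheres.

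### New results

Let $M=S^{n_1}\times\dots\times S^{n_N}$ be a product of unit spheres, with $N\ge1$ and all $n_i\ge2$. Let $\rho=\min_i n_i-1$ be its Ricci lower bound. Let $T$ be the optimal map between probability measures $e^{-V}\mathrm{vol}$ and $e^{-W}\mathrm{vol}$.

**Theorem 1.** Suppose $\operatorname{Lip}V+\operatorname{Lip}W\le\Lambda$, and put $L=\Lambda/\sqrt\rho$. Then $d(x,Tx)\le\Lambda/\rho$, and both $T$ and $T^{-1}$ are Lipschitz with constant
$$K(L)=(3+2L)e^{2L+4L^2}-2\ \le\ e^{8L+4L^2}.$$

Here $L$ is the Lipschitz bound after rescaling to $\mathrm{Ric}\ge1$, as in [FMS]. No smallness is assumed.

The order $L^2$ is necessary. On $S^n$, take $V$ constant and $W=-\Lambda|x_1|+\text{const}$. Then $T$ is the monotone rearrangement along meridians. Its derivative across the equator is the spherical average of $e^{\Lambda|x_1|}$, which tends to $\mathbb Ee^{L|Z|}\ge e^{L^2/2}$ as $n\to\infty$. The coefficient 4 is not claimed to be sharp.

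Call a nondecreasing function $m$ a *joint modulus* for $(V,W)$ if
$$|V(x)-V(x')|+|W(y)-W(y')|\le m(s)\quad\text{whenever } d(x,x'),\,d(y,y')\le s.$$

**Theorem 2.** Let $V,W$ be Borel functions with a continuous concave joint modulus $m\not\equiv0$, where $m(0)>0$ is allowed. Let $R>0$ solve $\rho R^2=24\,m(R)$. Define $\omega(r)=4r$ for $r\ge R$, and define $\omega(r)$ for $0<r<R$ by
$$\int_{\omega(r)}^{4R}e^{m(3s)/2}\,\frac{ds}s=\log\frac Rr. \tag{1}$$
Then $d(Tx,Tx')\le6\,\omega(d(x,x'))$, and likewise for $T^{-1}$. In particular:

* **(a) Bounded log-densities.** Take $m\equiv\operatorname{osc}V+\operatorname{osc}W$ and $\alpha=e^{-m/2}$. With $r=d(x,x')$,
$$d(Tx,Tx')\le24\max(r,\,R^{1-\alpha}r^{\alpha}).$$
* **(b) Dini log-densities.** If $\int_0^1m(s)\,ds/s<\infty$, then
$$\operatorname{Lip}T\le24\exp\int_0^{12R}\big(e^{m(s)/2}-1\big)\frac{ds}{s}.$$

**Corollary 3.** Theorems 1 and 2 hold, with $\rho=1$, for probability measures $e^{-V}\gamma_d$ and $e^{-W}\gamma_d$ on $\mathbb R^d$.

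The Lipschitz part of Corollary 3 is known, with a different constant, from [G1]. The bounded and Dini cases appear to be new in Gaussian space too.

**Theorem 4.** If $W$ is $L$-Lipschitz, the optimal map from $\gamma_d$ to the probability measure $e^{-W}\gamma_d$ satisfies
$$\operatorname{Lip}T\le\mathbb E\,e^{L|Z|}=2e^{L^2/2}\,\mathbb P(Z\le L).$$
Equality holds for $W(y)=-L|y_1|+\text{const}$, for every $d$ and $L$.

### Method and credit

The guiding idea comes from the analysis of Sinkhorn's algorithm by Conforti, Durmus and Greco [CDG], which builds on [Con]. Instead of bounding the Hessian of a potential pointwise, they control its *convexity profile*, a function of the length scale. Coupling by reflection then lets the curvature of the profile absorb the non-convex part of the data.

We apply this idea directly to the Monge–Ampère equation. A reflection becomes a second variation at a maximum point, in which points move in opposite directions. On spheres, we measure the profile along all orbits of one-parameter rotation groups, not only along geodesics. Rotations preserve the equation and the equation is concave, so no traces of curvature terms need to be estimated.

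Other ingredients have the following origins:

* Maximum principles for second differences go back to [Caf, Kol], and weighted second differences are used in [GS].
* The limit $\lambda\to0$ in Section 4 corresponds to the Euclidean corrector used in [G1].
* The concavity of the equation on spheres is due to Kim and McCann [KM] and Sei [Sei].
* Lemma 7 is a gradient estimate in the spirit of [DL].
* Section 7 is a one-dimensional comparison in the spirit of [AC].

## 2. Preliminaries

In Sections 2–5, $V$ and $W$ are smooth. Section 6 removes this assumption.

### The equation

We use the following published facts [McC, CMS, Loe, FKM, LTW]. The optimal map is $T(x)=\exp_x\nabla u(x)$ with $u\in C^\infty(M)$. The vector $p=\nabla u(x)$ lies in the convex set
$$D_x=\{p\in T_xM:\ \theta_i:=|p_i|<\pi\text{ for all }i\}.$$

Let $H(p)$ be the Hessian at $x$ of $\frac12d^2(\cdot,\exp_xp)$. It is block diagonal. Its $i$-th block has eigenvalue $1$ along $p_i$ and $\theta_i\cot\theta_i$ on $p_i^\perp$.

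The matrix $A=\nabla^2u+H(p)$ is positive definite, and $dT=d(\exp_x)_p\circ A$ with $\|d(\exp_x)_p\|\le1$. Finally,
$$\log\det A+j(p)=W(Tx)-V(x),\qquad j(p)=\sum_i(n_i-1)\log\frac{\sin\theta_i}{\theta_i}. \tag{2}$$

### Rotations

Let $\mathfrak g=\bigoplus_i\mathfrak{so}(n_i+1)$, with $\langle X,Y\rangle=\frac12\operatorname{tr}X^{\mathsf T}Y$. Conjugation $\mathrm{Ad}(e^X)$ is an isometry of $\mathfrak g$.

Write $a\wedge b=ab^{\mathsf T}-ba^{\mathsf T}$, block by block, so that $\langle a\wedge b,Y\rangle=\langle a,Yb\rangle$. For $x\in M$ and $p\in T_xM$,
$$|p\wedge x|=|p|,\qquad \exp_xp=e^{p\wedge x}x,\qquad |Yx|\le|Y|.$$
Duhamel's formula reads
$$\frac{d}{d\varepsilon}\Big|_{0}e^{X+\varepsilon Y}=e^X\int_0^1\mathrm{Ad}(e^{-\tau X})Y\,d\tau. \tag{3}$$
It implies
$$d(e^Xx,e^Yx)\le|X-Y|. \tag{4}$$

We also have
$$|[X,p\wedge x]|\le\pi|X|\qquad(p\in D_x). \tag{5}$$
To see this, work in one block and write $p=\theta e$ with $|e|=1$. Let $v'$ and $w'$ be the components of $Xx$ and $Xe$ orthogonal to both $x$ and $e$. Then $[X,e\wedge x]=w'\wedge x+e\wedge v'$, which has squared norm $|w'|^2+|v'|^2\le|X|^2$.

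**Lemma 5.** On $D_x$:

1. $H\le I$, and $p\mapsto H(p)(\xi,\xi)$ is concave for every $\xi$.
2. $j(p)+\rho|p|^2/6$ is concave.
3. For each unit $E\in\mathfrak g$, the function $\kappa(p)=1-H(p)(Ex,Ex)+\langle p,E^2x\rangle$ is convex and nonnegative.

*Proof.* In one block, Euler's expansions of $\cot$ and $\sin$ give
$$H(p)(\xi,\xi)=|\xi|^2-2\sum_{k\ge1}\frac{|p\wedge\xi|^2}{k^2\pi^2-|p|^2},$$
$$\log\frac{\sin\theta}\theta+\frac{\theta^2}6=\sum_{k\ge1}\Big[\log\Big(1-\frac{|p|^2}{k^2\pi^2}\Big)+\frac{|p|^2}{k^2\pi^2}\Big].$$
The function $(w,t)\mapsto|w|^2/t$ is jointly convex and nonincreasing in $t>0$. The function $t\mapsto\log(1-t)+t$ is concave and decreasing on $[0,1)$. This proves 1, 2, and the convexity of $\kappa$.

The first expansion also gives $1-\theta\cot\theta\ge\theta^2/3$. In one block, define $v',w'$ as above with $X=E$. Then
$$H(p)(Ex,Ex)-\langle p,E^2x\rangle=|Ex|^2-(1-\theta\cot\theta)|v'|^2+\theta\langle w',v'\rangle .$$
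Since $\theta\langle w',v'\rangle\le|w'|^2+\theta^2|v'|^2/4$, this is at most $|Ex|^2+|w'|^2\le|E|^2$. Summing over the blocks gives $\kappa\ge0$. ∎

### Profiles along orbits

For $x\in M$ and a unit $E\in\mathfrak g$, put
$$\varphi(t)=\varphi_{x,E}(t)=u(e^{tE}x)+t^2/2 .$$
With $v=Ex$ we have
$$\varphi''(0)=\nabla^2u(v,v)+\langle p,E^2x\rangle+1=A(v,v)+\kappa(p). \tag{6}$$
This is positive, since it equals $1$ when $v=0$. Moving the base point along the orbit shows that $\varphi''>0$ everywhere.

For $\lambda\in[0,1]$ write $\bar\lambda=1-\lambda$, and define
$$S(\lambda,x,X)=\lambda u(e^{\bar\lambda X}x)+\bar\lambda u(e^{-\lambda X}x)-u(x)+\tfrac12\lambda\bar\lambda|X|^2 .$$
This is a weighted second difference of $\varphi$. For $s<t$,
$$S\big(\lambda,\ e^{(\lambda t+\bar\lambda s)E}x,\ (t-s)E\big)=\lambda\varphi(t)+\bar\lambda\varphi(s)-\varphi(\lambda t+\bar\lambda s). \tag{7}$$

## 3. Reduction to one dimension

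At a contact point, equation (2) reduces to an inequality for $\varphi''$ alone.

**Lemma 6.** Let $m$ be a joint modulus, let $\lambda\in(0,1)$, and let $\Phi$ be $C^1$ near $r>0$. Suppose that
$$(x,X)\mapsto S(\lambda,x,X)-\lambda\bar\lambda\,\Phi(|X|)$$
has a local maximum at $(x,rE)$, where $|E|=1$. Put
$$a=\lambda\varphi''(\bar\lambda r)+\bar\lambda\varphi''(-\lambda r),\qquad b=\varphi''(0).$$
Then there is a number $\delta$ with
$$|\Phi'(r)-r|\le\delta\le|\Phi'(r)-r|+\pi r/2 \tag{8}$$
for which, with $D=r+\delta$ and
$$\ell=\lambda\,m(\bar\lambda D)+\bar\lambda\,m(\lambda D)-\tfrac\rho6\lambda\bar\lambda\,\delta^2,$$
we have $\ell\ge0$ and $a\ge e^{-\ell}b$.

*Proof.* Let $X=rE$, $u_+=u\circ e^{\bar\lambda X}$ and $u_-=u\circ e^{-\lambda X}$. At $x$, set
$$p_\pm=\nabla u_\pm\in D_x,\qquad A_\pm=\nabla^2u_\pm+H(p_\pm)>0,\qquad\delta=|p_+-p_-|.$$

*Varying $x$.* We get $\lambda p_++\bar\lambda p_-=p$ and $\lambda\nabla^2u_++\bar\lambda\nabla^2u_-\le\nabla^2u$. By concavity of $H$,
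$$\bar A:=\lambda A_++\bar\lambda A_-\le A. \tag{9}$$
Also $|p_+-p|=\bar\lambda\delta$ and $|p_--p|=\lambda\delta$.

*Varying $X$.* By (3),
$$\int_0^1\Big[\mathrm{Ad}(e^{\tau\bar\lambda X})(p_+\wedge x)-\mathrm{Ad}(e^{-\tau\lambda X})(p_-\wedge x)\Big]d\tau=(\Phi'(r)-r)E .$$
These conjugations fix $E$. Pairing with $E$ therefore gives $\langle(p_+-p_-)\wedge x,E\rangle=\Phi'(r)-r$, and hence the lower bound in (8).

By (5), $\mathrm{Ad}(e^{sX})$ moves $p_\pm\wedge x$ by at most $\pi r|s|$. So the integral differs from $(p_+-p_-)\wedge x$ by at most $\pi r/2$. This gives the upper bound in (8).

*Using the equation.* Let $x_+=e^{\bar\lambda X}x$ and $x_-=e^{-\lambda X}x$. Since rotations are isometries, (2) gives
$$\log\det A_\pm+j(p_\pm)=W(Tx_\pm)-V(x_\pm).$$
Moreover $Tx_+=e^{\bar\lambda X}\exp_xp_+$. By (4), both $d(x_+,x)$ and $d(Tx_+,Tx)$ are at most $\bar\lambda D$. Likewise $d(x_-,x)$ and $d(Tx_-,Tx)$ are at most $\lambda D$.

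By Lemma 5, $j(p)-\lambda j(p_+)-\bar\lambda j(p_-)\ge\rho\lambda\bar\lambda\delta^2/6$. Using the concavity of $\log\det$, we obtain
$$\log\det\bar A-\log\det A\ \ge\ \lambda\log\det A_++\bar\lambda\log\det A_--\log\det A\ \ge\ -\ell .$$
By (9), the eigenvalues of $A^{-1}\bar A$ lie in $(0,1]$. Their product is at least $e^{-\ell}$. Hence $\ell\ge0$ and $\bar A\ge e^{-\ell}A$.

Finally, apply (6) to $u_\pm$ and use part 3 of Lemma 5:
$$a=\bar A(v,v)+\lambda\kappa(p_+)+\bar\lambda\kappa(p_-)\ge e^{-\ell}A(v,v)+\kappa(p)\ge e^{-\ell}b.\qquad∎$$

## 4. Proof of Theorem 1 for smooth data

**Lemma 7.** $\|\nabla u\|_\infty\le(\operatorname{Lip}V+\operatorname{Lip}W)/\rho$.

*Proof.* Let $J(x)=\nabla u(x)\wedge x\in\mathfrak g$. For $Y\in\mathfrak g$, the function $u_t=u\circ e^{tY}$ solves
$$\log\det\big(\nabla^2u_t+H(\nabla u_t)\big)+j(\nabla u_t)=W(e^{tY}\exp_x\nabla u_t)-V(e^{tY}x),$$
and $\partial_tu_t|_{t=0}=\langle J,Y\rangle$. Differentiating at $t=0$ gives, componentwise in $\mathfrak g$,
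$$\operatorname{tr}(A^{-1}\nabla^2J)+\partial_BJ=\nabla W(Tx)\wedge Tx-\nabla V(x)\wedge x,$$
where $B$ is a vector field independent of $Y$. The right side has norm at most $\Lambda_0:=\operatorname{Lip}V+\operatorname{Lip}W$.

At a maximum of $|J|^2=|p|^2$ it follows that
$$\operatorname{tr}\big(A^{-1}\,dJ^{\mathsf T}dJ\big)\le\Lambda_0|p| .$$

Now $dJ(\xi)=(\nabla^2u\,\xi)\wedge x+p\wedge\xi$, and the two terms are orthogonal. Let $G$ be defined like $H$, with $\theta_i/\sin\theta_i$ in place of $\theta_i\cot\theta_i$. Then $|p\wedge\xi|^2=\langle(G^2-H^2)\xi,\xi\rangle$, so
$$dJ^{\mathsf T}dJ=(A-H)^2+G^2-H^2.$$
Using $\|A^{1/2}-A^{-1/2}G\|_{\rm HS}^2\ge0$, we find
$$\begin{aligned}\operatorname{tr}(A^{-1}dJ^{\mathsf T}dJ)&=\operatorname{tr}A+\operatorname{tr}(A^{-1}G^2)-2\operatorname{tr}H\\&\ge2\operatorname{tr}(G-H)=2\sum_i(n_i-1)\,\theta_i\tan\frac{\theta_i}2\ \ge\ \rho|p|^2.\end{aligned}$$
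Thus $\rho|p|\le\Lambda_0$. ∎

This proves the displacement bound. For the Lipschitz bound we may assume $\Lambda>\Lambda_0$, by continuity of $K$. Then $\|\nabla u\|_\infty<\Lambda/\rho$.

**The profile.** Put $r_1=\rho^{-1/2}$ and $P_1=r_1+2\Lambda/\rho=(1+2L)r_1$. On $[0,P_1]$, the function
$$z(P)=(3+2L)e^{2\Lambda(P_1-P)}-2$$
decreases from $K=K(L)$ to $1+2L$. Hence $P\mapsto r=P/z(P)$ is a diffeomorphism onto $[0,r_1]$. Let $P(r)$ be its inverse, and set $\Phi(r)=\int_0^rP$. Then
$$r\le P(r)\le Kr,\qquad \frac{P}{rP'}=1+2\Lambda(P+2r). \tag{10}$$

**A contact point.** We claim that $\varphi_{x,E}''(0)\le K$ for all $x$ and $E$. Suppose not. Since $\Phi(r)\le Kr^2/2$, there is $\eta>0$ such that for every $\lambda\in(0,1)$,
$$\max_{x\in M,\ |X|\le r_1}\Big[\frac{S(\lambda,x,X)}{\lambda\bar\lambda}-\Phi(|X|)\Big]\ge\eta .$$
Let $(x,rE)$ be a maximiser, with $r=r_\lambda$.

Since $u$ is smooth, $\varphi''$ and $\varphi'''$ are bounded uniformly in $x$ and $E$. In particular $S/(\lambda\bar\lambda)\le Cr^2$, so $r_\lambda$ is bounded away from $0$. Also $r_\lambda<r_1$, because at $r=r_1$ the radial derivative of the bracket is
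$$\varphi'(\bar\lambda r_1)-\varphi'(-\lambda r_1)-P_1\le r_1+2\|\nabla u\|_\infty-P_1<0 .$$
So Lemma 6 applies, with $m(s)=\Lambda s$ and $D\le P+\pi r/2$. It gives
$$a\ge\big(1-2\lambda\Lambda(P+\pi r/2)\big)\,b. \tag{11}$$

**Reflection.** By (7), the function
$$(s,t)\mapsto\lambda\varphi(t)+\bar\lambda\varphi(s)-\varphi(\lambda t+\bar\lambda s)-\lambda\bar\lambda\Phi(t-s)$$
has a local maximum at $(-\lambda r,\bar\lambda r)$. Its $s$-derivative vanishes there, so $\varphi'(0)-\varphi'(-\lambda r)=\lambda P$. Therefore
$$b=P/r+O(\lambda).$$

Fix $\beta\ge2$ and take the second derivative in the direction $(1,1-\beta)$. Since $(1-\beta)^2\ge1$ and $\varphi''>0$,
$$a\le\lambda(1-\beta)^2\varphi''(\bar\lambda r)+\bar\lambda\varphi''(-\lambda r)\le(1-\lambda\beta)^2b+\lambda\bar\lambda\beta^2P'(r).$$
Combine this with (11), subtract $b$, and divide by $\lambda b$. Let $\lambda\to0$ along a sequence for which $r_\lambda\to r\in(0,r_1]$. With $\tau=rP'(r)/P(r)\in(0,1)$, we obtain
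$$2\beta-\tau\beta^2\le2\Lambda(P+\pi r/2)\qquad\text{for all }\beta\ge2 .$$
For $\beta=1+1/\tau$, the left side equals $1/\tau-\tau$. By (10), this is at least $1/\tau-1=2\Lambda(P+2r)$. Since $2>\pi/2$, we have a contradiction, and the claim follows.

**Conclusion.** Take $E=e\wedge x$ for a unit $e\in T_xM$. Its orbit is a geodesic, so the claim gives $\nabla^2u+I\le K$. Hence $0<A\le K$ and $\|dT\|\le K$. Exchanging $V$ and $W$ gives the same bound for $T^{-1}$.

The inequality $K\le e^{8L+4L^2}$ follows from
$$(3+2L)e^{2L}\le e^{8L}+2-8L^2\le e^{8L}+2e^{-4L^2},$$
where the first step compares Taylor coefficients. ∎

## 5. Proof of Theorem 2 for smooth data

By concavity, $m(s)/s^2$ decreases strictly from $\infty$ to $0$. So $R$ is well defined, and $24\,m(s)<\rho s^2$ for $s>R$. By (1), $\omega$ is increasing, $\omega(0+)=0$, and $\omega(r)/r$ is nonincreasing and at least $4$.

Steps 1 and 2 prove that
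$$S(\lambda,x,X)\le\lambda\bar\lambda\,|X|\,\omega(|X|)\qquad\text{for all }\lambda,x,X. \tag{12}$$

**Step 1: large scales.** Take $\lambda=\frac12$ and $\Phi(r)=Rr+r^2$. The function $S-\frac14\Phi(|X|)$ vanishes at $X=0$ and tends to $-\infty$ as $|X|\to\infty$.

Suppose it has a positive maximum. Lemma 6 gives $\delta\ge R+r$, so $D\le2\delta$ and
$$0\le\ell\le m(\delta)-\rho\delta^2/24<0,$$
which is impossible. Hence
$$\varphi(h)+\varphi(-h)-2\varphi(0)\le R|h|+2h^2.$$
By convexity, the same bound holds for $\varphi(h)-\varphi(0)-h\varphi'(0)$. Apply it at $h=\bar\lambda r$ and $h=-\lambda r$, with weights $\lambda$ and $\bar\lambda$:
$$S(\lambda,x,rE)\le\lambda\bar\lambda(2Rr+2r^2).$$
This proves (12) for $|X|\ge R$.

**Step 2: small scales.** For $\varepsilon>0$, define $\omega_\varepsilon$ by (1) with $m+\varepsilon$ in place of $m$ and the same $R$. Let $\Phi(r)=r\omega_\varepsilon(r)$. On $(0,R)$ we have $\omega_\varepsilon\ge4r$ and
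$$\Phi'=(1+\vartheta)\,\omega_\varepsilon,\qquad\vartheta=e^{-(m(3\omega_\varepsilon)+\varepsilon)/2}.$$

Suppose $S-\lambda\bar\lambda\Phi(|X|)$ has a positive maximum over $\lambda\in[0,1]$, $x\in M$ and $|X|\le R$. At a maximiser $(\lambda,x,rE)$ we have $0<\lambda<1$ and, by Step 1, $0<r<R$. In Lemma 6 we have $D\le\Phi'+\pi r/2\le3\omega_\varepsilon$, so
$$a\ge e^{-m(3\omega_\varepsilon)}\,b>\vartheta^2b. \tag{13}$$

Varying $r$ gives $\varphi'(\bar\lambda r)-\varphi'(-\lambda r)=\Phi'(r)$. By (7), the function
$$(s,k)\mapsto k\varphi(s+r)+(1-k)\varphi(s)-\varphi(s+kr)-k(1-k)\Phi(r)$$
has a local maximum at $(-\lambda r,\lambda)$. Its second derivative in the direction $(1,w/r)$ gives
$$a-(1+w)^2b+\frac{2w}{r^2}\big(r\Phi'+w\Phi\big)\le0 .$$
Choose $w=-r\Phi'/\Phi=-(1+\vartheta)$, so that the middle point moves opposite to the two outer points. The last term vanishes, leaving $a\le\vartheta^2b$. This contradicts (13). Letting $\varepsilon\to0$ proves (12).

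**Step 3: from the profile to the map.** Divide (12) by $\lambda$ and let $\lambda\to0$. Together with the convexity of $\varphi$, this gives, for $J(x)=\nabla u(x)\wedge x$ and all $Y\in\mathfrak g$,
$$-\tfrac12|Y|^2\le u(e^Yx)-u(x)-\langle J(x),Y\rangle\le|Y|\,\omega(|Y|). \tag{14}$$

Let $r=d(x,x')$, and write $x'=e^Xx$ with $|X|=r$. For any $Y$ with $|Y|=r$, (14) gives
$$u(e^Ye^Xx)\ge u(x)+\langle J(x),X\rangle+\langle J(x'),Y\rangle-r^2,$$
$$u(e^{X+Y}x)\le u(x)+\langle J(x),X+Y\rangle+2r\,\omega(2r).$$

In each block, the Lie–Trotter bound for skew-symmetric matrices gives
$$\|e^{Y_i}e^{X_i}-e^{X_i+Y_i}\|_{\rm op}\le\tfrac12\|[X_i,Y_i]\|_{\rm op}\le|X_i||Y_i|.$$
Geodesic distance is at most $\pi/2$ times chordal distance, and $u$ is $\pi$-Lipschitz in each factor. So $u(e^Ye^Xx)$ and $u(e^{X+Y}x)$ differ by at most $\frac{\pi^2}2\sum_i|X_i||Y_i|\le5r^2$.

Optimising over $Y$ yields
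$$|J(x')-J(x)|\le2\omega(2r)+6r\le4\omega(r)+6r.$$
Since $Tx=e^{J(x)}x$, inequality (4) gives
$$d(Tx,Tx')\le r+|J(x')-J(x)|\le6\,\omega(r).$$

For (a), equation (1) gives $\omega(r)=4R^{1-\alpha}r^\alpha$ on $(0,R)$. For (b), rewrite (1) as
$$\frac{\omega(r)}r=4\exp\int_{\omega(r)}^{4R}\big(e^{m(3s)/2}-1\big)\frac{ds}s.\qquad∎$$

## 6. Approximation, quotients and Corollary 3

**Nonsmooth data.** Convolve $V$ and $W$ with smooth approximate identities on the group $\prod_iSO(n_i+1)$, and renormalise by constants. This preserves the Lipschitz bounds and the joint modulus. The densities converge in $L^1$.

The corresponding optimal maps and their inverses are equicontinuous, so they converge uniformly along a subsequence. By stability [Vil, Theorem 5.20] and uniqueness [McC], the limits are continuous representatives of $T$ and $T^{-1}$. This completes the proofs of Theorems 1 and 2.

**Quotients.** Suppose $V$ and $W$ are invariant under a compact group $\Gamma$ of isometries. By uniqueness, $T$ commutes with $\Gamma$. It therefore descends to $M/\Gamma$, with the same modulus of continuity and no larger displacement.

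The descended map is optimal. Indeed, any plan on $M/\Gamma$ lifts to a plan of equal cost, by choosing nearest representatives and averaging over $\Gamma$. In particular, Theorems 1 and 2 hold on real, complex and quaternionic projective spaces, with $\rho$ taken from the sphere of which they are quotients.

**Proof of Corollary 3.** On $S^n$, let $\pi_n(x)=\sqrt{n-1}\,(x_1,\dots,x_d)$. Use the potentials $V\circ\pi_n$ and $W\circ\pi_n$, renormalised. They have joint modulus $m(\sqrt{n-1}\,\cdot)$ and are invariant under $\Gamma=O(n+1-d)$.

The quotient $S^n/\Gamma$ is a $d$-dimensional hemisphere, which $\pi_n$ identifies with a ball in $\mathbb R^d$. Let $d_n$ be its distance multiplied by $\sqrt{n-1}$. Then $d_n(y,y')\ge|y-y'|$, and $d_n(y,y')\to|y-y'|$ locally uniformly. With respect to $d_n$, the descended maps $T_n$ satisfy the conclusions of Theorems 1 and 2 with $\rho=1$.

The source density is proportional to
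$$e^{-V(y)}\Big(1-\frac{|y|^2}{n-1}\Big)_+^{(n-d-1)/2}.$$
Since $V$ grows at most linearly, the source converges in total variation to $e^{-V}\gamma_d$. The same holds for the target.

Tightness and local equicontinuity show that the $T_n$ are locally uniformly bounded. So a subsequence converges locally uniformly to a map $T$ that pushes $e^{-V}\gamma_d$ to $e^{-W}\gamma_d$ and satisfies the stated bounds. The graph of $T_n$ is $d_n^2$-cyclically monotone, so the graph of $T$ is cyclically monotone. Hence $T$ is the optimal map. The same argument applies to $T^{-1}$. ∎

## 7. Proof of Theorem 4

We may assume $L>0$. By mollification and stability, we may also assume $W$ is smooth. Then $T^{-1}=\nabla\psi$ with $\psi$ smooth [CF, Corollary 1]. By Corollary 3,
$$K^{-1}\le\nabla^2\psi\le K,\qquad|\nabla\psi(y)-y|\le L. \tag{15}$$
The Monge–Ampère equation is
$$\log\det\nabla^2\psi=\tfrac12|\nabla\psi|^2-\tfrac12|y|^2-W. \tag{16}$$
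We show that the integrated convexity profile of $\psi$, in the sense of [CDG], is bounded below by a one-dimensional model.

**The model.** Let $\Theta$ be the increasing map from the probability measure proportional to $e^{L|t|}\gamma_1$ to $\gamma_1$. For $t\ge0$,
$$\mathbb P(Z>\Theta(t))=\frac{\mathbb P(Z>t-L)}{2\,\mathbb P(Z\le L)}.$$
Thus $\Theta(0)=0$, $\Theta(t)\ge\max(0,t-L)$, and $\Theta'(0)=1/\mathbb Ee^{L|Z|}$.

Let $\mathcal M(x)=\int_0^\infty e^{-x\tau-\tau^2/2}d\tau$ be Mills' ratio, which is decreasing. For $t>0$,
$$\Theta'=\frac{\mathcal M(\Theta)}{\mathcal M(t-L)}\le1,$$
$$\frac{\Theta''}{\Theta'}=\Theta\Theta'-(t-L)=\frac{\Theta\,\mathcal M(\Theta)-(t-L)\mathcal M(t-L)}{\mathcal M(t-L)}\ge0 .$$
The last inequality holds because $x\mathcal M(x)=\int_0^\infty e^{-v-v^2/(2x^2)}dv$ is increasing for $x>0$.

Hence $\sigma_0(s)=2\Theta(s/2)$ is increasing and convex on $[0,\infty)$, satisfies $\sigma_0(s)\le s$, and solves
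$$4\sigma_0''/\sigma_0'=\sigma_0\sigma_0'-s+2L. \tag{17}$$

For $y\ne y'$, write
$$s=|y-y'|,\qquad f=\frac{y-y'}s,\qquad\nabla\psi(y)-\nabla\psi(y')=hf+z\ \text{ with } z\perp f.$$

**Claim: $h\ge\sigma_0(s)$.**

The claim proves the upper bound, because $\sigma_0(s)\ge\Theta'(0)s$. For $W=-L|y_1|+\text{const}$ the optimal map is $(\Theta^{-1}(x_1),x_2,\dots,x_d)$, which gives equality.

**A contact point.** Suppose the claim fails. Then for some $c\in(0,1)$ and $\sigma=c\sigma_0$, the function $F(y,y')=\sigma(s)-h$ is positive somewhere. By (15),
$$F\le\min\big(s,\ 2L-(1-c)s\big).$$
Let $\chi(y)=\log(1+|y|^2)$. For small $\varepsilon>0$, the function $F-\varepsilon\chi(y)$ attains a positive maximum. At the maximum point, $s$ lies in a compact subset of $(0,\infty)$ independent of $\varepsilon$.

At that point put $P=\nabla^2\psi(y)$, $Q=\nabla^2\psi(y')$ and $q=\sigma'f-z/s$. The first-order conditions are
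$$Pf=q-\varepsilon\nabla\chi(y),\qquad Qf=q .$$

Consider a variation $(\xi,\xi')$ of $(y,y')$. Write $\eta=\xi-\xi'=\eta_ff+\eta_\perp$ with $\eta_\perp\perp f$, and put $\zeta=P\xi-Q\xi'$. The second derivative of $F$ in this direction is
$$-\nabla^3\psi(y)(f,\xi,\xi)+\nabla^3\psi(y')(f,\xi',\xi')+\mathcal E(\xi,\xi'),$$
where
$$\mathcal E=\sigma''\eta_f^2+\Big(\frac{\sigma'}s+\frac h{s^2}\Big)|\eta_\perp|^2-\frac2s\langle\zeta,\eta_\perp\rangle+\frac2{s^2}\eta_f\langle z,\eta\rangle .$$

Sum this over the pairs $\xi_k=P^{-1/2}e_k$ and $\xi_k'=Q^{-1/2}e_k'$, where $(e_k)$ and $(e'_k)$ are arbitrary orthonormal bases. By (16), the third derivatives sum to
$$-\langle Pf,\nabla\psi(y)\rangle+\langle Qf,\nabla\psi(y')\rangle+s+\langle\nabla W(y)-\nabla W(y'),f\rangle .$$
Both $|\nabla\chi||\nabla\psi|$ and $\nabla^2\chi$ are bounded. Also $\langle q,hf+z\rangle=\sigma'h-|z|^2/s\le\sigma\sigma'$. The second-order condition therefore gives
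$$\sum_k\mathcal E(\xi_k,\xi_k')\le\sigma\sigma'-s+2L+O(\varepsilon). \tag{18}$$

By (15), we can let $\varepsilon\to0$ along a sequence for which $s,f,h,z,P,Q$ converge. In the limit, $P$ and $Q$ are positive definite, $Pf=Qf=q$, and $h\ge0$. Moreover (18) holds without the error term, for every $P$-orthonormal basis $(\xi_k)$ and every $Q$-orthonormal basis $(\xi_k')$.

**Reflection along $f$.** Since $\langle Pf,f\rangle=\langle Qf,f\rangle=\sigma'$, we may take $\xi_1=-\xi_1'=f/\sqrt{\sigma'}$. Then
$$\mathcal E(\xi_1,\xi_1')=4\sigma''/\sigma'.$$

**The other directions.** The hyperplane $q^\perp$ is both the $P$-orthogonal and the $Q$-orthogonal complement of $f$. Choose a basis $b_2,\dots,b_d$ of it that is orthogonal for both forms. Put $P_k=\langle Pb_k,b_k\rangle$ and $Q_k=\langle Qb_k,b_k\rangle$, and take
$$\xi_k=b_k/\sqrt{P_k},\qquad\xi_k'=b_k/\sqrt{Q_k}.$$
For these pairs $\langle\eta,q\rangle=0$. This has two consequences. First, $\langle z,\eta\rangle=s\sigma'\eta_f$. Second, $\langle\zeta,f\rangle=0$, so
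$$\langle\zeta,\eta_\perp\rangle=\langle\zeta,\eta\rangle=\big(P_k^{1/2}-Q_k^{1/2}\big)\big(P_k^{-1/2}-Q_k^{-1/2}\big)\le0 .$$
Thus all four terms of $\mathcal E(\xi_k,\xi_k')$ are nonnegative for $k\ge2$.

Inequality (18) now gives $4\sigma''/\sigma'\le\sigma\sigma'-s+2L$. By (17), this says $\sigma_0\sigma_0'\le c^2\sigma_0\sigma_0'$, which is false. This proves the claim and Theorem 4. ∎

## References

- [AC] B. Andrews, J. Clutterbuck, *Proof of the fundamental gap conjecture*, J. Amer. Math. Soc. 24 (2011).
- [Caf] L. Caffarelli, *Monotonicity properties of optimal transportation and the FKG and related inequalities*, Comm. Math. Phys. 214 (2000).
- [CDG] G. Conforti, A. Durmus, G. Greco, *Quantitative contraction rates for Sinkhorn's algorithm: beyond bounded costs and compact marginals*, arXiv (2023).
- [CF] D. Cordero-Erausquin, A. Figalli, *Regularity of monotone transport maps between unbounded domains*, Discrete Contin. Dyn. Syst. 39 (2019).
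- [CMS] D. Cordero-Erausquin, R. McCann, M. Schmuckenschläger, *A Riemannian interpolation inequality à la Borell, Brascamp and Lieb*, Invent. Math. 146 (2001).
- [Con] G. Conforti, *Weak semiconvexity estimates for Schrödinger potentials and logarithmic Sobolev inequality for Schrödinger bridges*, Probab. Theory Related Fields 189 (2024).
- [DL] P. Delanoë, G. Loeper, *Gradient estimates for potentials of invertible gradient-mappings on the sphere*, Calc. Var. PDE 26 (2006).
- [FKM] A. Figalli, Y.-H. Kim, R. McCann, *Regularity of optimal transport maps on multiple products of spheres*, J. Eur. Math. Soc. 15 (2013).
- [FMS] M. Fathi, D. Mikulincer, Y. Shenfeld, *Transportation onto log-Lipschitz perturbations*, Calc. Var. PDE 63 (2024); arXiv:2305.03786.
- [G1] M. Gwóźdź, *Caffarelli estimates under Lipschitz perturbations*, arXiv:2609.04052.
- [G2] M. Gwóźdź, *Dimension-free Lipschitz bounds for Brenier maps to compact log-concave targets*, arXiv:2608.15906.
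- [GeS] Y. Ge, J. Serres, *A generalization of Caffarelli's contraction theorem to nearly spherical manifolds*, arXiv:2512.01496.
- [GS] N. Gozlan, M. Sylvestre, *Global regularity estimates for optimal transport via entropic regularisation*, arXiv:2501.11382.
- [KM] Y.-H. Kim, R. McCann, *Towards the smoothness of optimal maps on Riemannian submersions and Riemannian products (of round spheres in particular)*, J. Reine Angew. Math. 664 (2012).
- [Kol] A. Kolesnikov, *Global Hölder estimates for optimal transportation*, Math. Notes 88 (2010).
- [Liu] J. Liu, *Hölder regularity of optimal mappings in optimal transportation*, Calc. Var. PDE 34 (2009).
- [Loe] G. Loeper, *Regularity of optimal maps on the sphere: the quadratic cost and the reflector antenna*, Arch. Ration. Mech. Anal. 199 (2011).
- [LTW] J. Liu, N. Trudinger, X.-J. Wang, *Interior $C^{2,\alpha}$ regularity for potential functions in optimal transportation*, Comm. PDE 35 (2010).
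- [McC] R. McCann, *Polar factorization of maps on Riemannian manifolds*, Geom. Funct. Anal. 11 (2001).
- [Sei] T. Sei, *A Jacobian inequality for gradient maps on the sphere and its application to directional statistics*, Comm. Statist. Theory Methods 42 (2013).
- [Vil] C. Villani, *Optimal Transport: Old and New*, Springer, 2009.
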